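\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\Oc}{\mathcal O}\newcommand{\Uc}{\mathcal U}\newcommand{\Tg}{\mathcal T}
\newcommand{\Tc}{T_{\mathsf c}}\newcommand{\Obs}{\mathsf{Obs}}\newcommand{\supp}{\mathsf{supp}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
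\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\mathsf{Re}\,}\renewcommand{\Im}{\mathsf{Im}\,}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\newcommand{\stepp}{\noindent$\bullet$\quad}

\begin{document}

\title[Kolmogorov-type equations and arbitrary observation sets]{Observability of Kolmogorov-type equations through arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_tu+b(y)\partial_xu-\partial_{yy}u=0$ on a cylinder, with Dirichlet conditions, observed through any open part of the interior or of the boundary. The profile $b$ is either monotone, or non-negative with a quadratic minimum. We show that the critical time lies between the values of one explicit geometric quantity on the observation set and on its closure. For the quadratic degeneracy this proves the optimality conjectured by Koenig, apart from borderline sets. For the classical Kolmogorov equation it gives a dichotomy: observability holds in every time if the set meets all the vertical lines, and in no time if its closure misses one of them. The proof uses a Cauchy problem in the variable $y$, solved in Gevrey classes, and a propagation theorem for the supports of local solutions.
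\end{abstract}

\maketitle

\section{Introduction}

We ask from which sets, and in how much time, a two-dimensional Kolmogorov-type equation can be observed. We fix $\ell_-,\ell_+>0$ and work on the cylinder $\Omega=\T\times I$, with $\T=\R/2\pi\Z$ and $I=]-\ell_-,\ell_+[$. Given a real function $b$ on $\bar I$, we set $P=\partial_t+b(y)\partial_x-\partial_{yy}$ and consider
\begin{equation}\label{eq-K}
\begin{cases}
Pu=0&\text{on }]0,+\infty[\times\Omega,\\
u=0&\text{on }]0,+\infty[\times\partial\Omega,\\
u(0)\in L^2(\Omega).
\end{cases}
\end{equation}
We treat two classes of profiles. To each profile we attach a velocity $c$ and a function $D\geq0$ on $\bar I$.

\begin{enumerate}
\item[(M)] \emph{Monotone profiles.} Here $b\in C^1(\bar I)$ and $b'$ does not vanish on $\bar I$. We let $c$ be the element of $b(\bar I)$ closest to $0$, and $D=0$. The classical Kolmogorov equation is the case $b(y)=y$.
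\item[(Q)] \emph{Quadratic degeneracy.} Here $b=c+q^2$, where $c\geq0$, $q\in C^3(\bar I)$, $q(0)=0$ and $q'>0$ on $\bar I$. We set
\[
D(y)=\frac1{q'(0)}\int_0^yq(s)\,ds .
\]
For $b(y)=y^2$ this gives $D(y)=y^2/2$.
\end{enumerate}

An \emph{observation set} is a non-empty union $\Oc=\omega\cup\Gamma$, where $\omega$ is open in $\Omega$ and $\Gamma$ is open in $\partial\Omega$. We denote by $\pi:\bar\Omega\to\T$ the projection $(x,y)\mapsto x$. A solution of \eqref{eq-K} is called \emph{regular} if $u(0)$ is a trigonometric polynomial in $x$ with coefficients in $H^2(I)\cap H_0^1(I)$.

\begin{definition}
The problem \eqref{eq-K} is observable through $\Oc$ in time $T>0$ if there is $C>0$ such that every regular solution satisfies
\begin{equation}\label{eq-obs}
\nr{u(T)}_{L^2(\Omega)}\leq C\,\Obs_T(u),\quad\text{where}\quad
\Obs_T(u)^2=\int_0^T\Big(\nr{u(t)}_{L^2(\omega)}^2+\nr{\partial_yu(t)}_{L^2(\Gamma)}^2\Big)dt .
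\end{equation}
The critical time $\Tc\in[0,+\infty]$ is the infimum of these times.
\end{definition}

This property is dual to the null-controllability of the adjoint equation, with a distributed control on $\omega$ and a Dirichlet control on $\Gamma$. Since the equation is smoothing, asking for \eqref{eq-obs} for all solutions leads to the same critical time.\\

For the heat equation on a smooth bounded domain, the critical time is zero for every observation set \cite{LR,FI}. For the Kolmogorov equation the first results are due to Beauchard and Zuazua \cite{BZ}. In the whole phase space, small-time observability holds through sets which are sufficiently spread out \cite{LRM} (see also \cite{BEP}). On the cylinder with periodic-type conditions in $y$, it holds through any open set \cite{Bea}.

Dirichlet conditions change the picture. The $n$-th Fourier mode in $x$ is then damped only at the rate $\abs n^{2/3}$ for $b(y)=y$, and $\abs n^{1/2}$ for $b(y)=y^2$. This is too weak for the Lebeau--Robbiano method to localize the observation in $x$. As far as we know, the available positive results all require a whole horizontal circle to be observed.

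\begin{theorem}[\cite{Bea}]
Let $I=]-1,1[$ and $\Oc=\T\times]y_1,y_2[$. If $b(y)=y$, or if $b(y)=y^2$ and $y_1<0<y_2$, then $\Tc=0$. If $b(y)=y^2$ and $y_1>0$, then $y_1^2/2\leq\Tc<+\infty$.
\end{theorem}

\begin{theorem}[\cite{DR}]\label{th-DR}
Assume {\rm(Q)} with $c=0$, and let $\Oc=\partial\Omega$. Then $\Tc$ lies between the minimum and the maximum of $D(-\ell_-)$ and $D(\ell_+)$.
\end{theorem}

On the basis of a toy model, Beauchard, Helffer, Henry and Robbiano \cite{BHHR} suggested that a geometric condition on $\Oc$ should be necessary, both for $b(y)=y$ and for $b(y)=y^2$. Koenig confirmed this for the second profile.

\begin{theorem}[\cite{Koe}]\label{th-Koenig}
Let $I=]-1,1[$, $b(y)=y^2$ and $\Oc=\omega$. If $\bar\omega$ misses a segment $\{x_0\}\times]-a,a[$, then $\Tc\geq a^2/2$. If $\pi(\omega)$ is not dense, then $\Tc=+\infty$.
\end{theorem}

He asked whether the bound $a^2/2$ is optimal, and conjectured that it is, at least for some geometries.\\

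Our main result describes the geometric condition and the critical time together. For $E\subset\bar\Omega$ we set
\begin{equation}\label{def-T}
\Tg(E)=\sup_{x\in\T}\ \inf\big\{t+D(y)\,:\,t\geq0,\ (x+ct,y)\in E\big\}\in[0,+\infty],
\end{equation}
with $\inf\emptyset=+\infty$.

\begin{theorem}\label{th-main}
Assume {\rm(M)} or {\rm(Q)}, and let $\Oc$ be any observation set.
\begin{enumerate}[\rm(i)]
\item If $T>\Tg(\Oc)$, then \eqref{eq-K} is observable through $\Oc$ in time $T$.
\item If $T<\Tg(\bar\Oc)$, then \eqref{eq-K} is not observable through $\Oc$ in time $T$.
\item If $c\neq0$, then $\Tc=\Tg(\Oc)=\Tg(\bar\Oc)$.
\end{enumerate}
\end{theorem}

No regularity or connectedness is required of $\Oc$. We spell out the two cases which have been studied before. The first is the classical equation.

\begin{theorem}\label{th-classical}
Let $b(y)=y$, or more generally let $b$ be a monotone profile which vanishes somewhere on $\bar I$.
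\begin{enumerate}[\rm(i)]
\item If $\pi(\Oc)=\T$, then \eqref{eq-K} is observable through $\Oc$ in every time $T>0$.
\item If $\pi(\Oc)$ is not dense in $\T$, then there is no time in which \eqref{eq-K} is observable through $\Oc$.
\end{enumerate}
\end{theorem}

Thus finitely many small disjoint discs are enough in arbitrarily small time, provided that their projections cover $\T$. On the other hand, the complement of an arbitrarily thin vertical strip is never enough. The second case is the equation of \cite{DR}.

\begin{theorem}\label{th-quadratic}
Let $b=q^2$ with $q$ as in {\rm(Q)}. If $\Tg(\Oc)=\Tg(\bar\Oc)$, then
\[
\Tc=\frac1{q'(0)}\ \sup_{x\in\T}\ \inf_{y\,:\,(x,y)\in\Oc}\ \int_0^yq(s)\,ds .
\]
\end{theorem}

The best lower bound given by Theorem \ref{th-Koenig} is $\Tg(\bar\omega)$, so this answers Koenig's question for all such sets. For $\Oc=\partial\Omega$, the critical time is the lower bound of Theorem \ref{th-DR}. Formulas of the same sup--inf type are known for Grushin-type equations with particular non-rectangular observation sets \cite{DK,DKR,BHT}.

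\begin{remark}
When $c=0$, the equality $\Tg(\Oc)=\Tg(\bar\Oc)$ holds if each vertical section of $\bar\Oc$ is the closure of the corresponding section of $\Oc$. This covers the region between two disjoint continuous graphs. It is also generic in the following sense. If $\omega_r$ is the open $r$-neighborhood in $\Omega$ of any non-empty set, then $\Tg(\omega_{r'})\leq\Tg(\bar\omega_r)\leq\Tg(\omega_r)$ for $r'>r$, so equality holds for all but countably many $r$. Some restriction is needed, since removing a vertical line from $\omega$ makes $\Tg(\omega)$ infinite without changing \eqref{eq-obs}. We do not determine $\Tc$ when the two bounds differ, and we do not discuss the case $T=\Tc$.
\end{remark}

The least expected statement is Theorem \ref{th-classical}.(ii). Theorem \ref{th-Koenig} is proved with packets of weakly damped modes which stay at rest, and an adaptation of that construction to a linear profile is sketched in the appendix of \cite{Koe}. But for $b(y)=y$ on $]-1,1[$, the weakly damped modes are boundary layers which travel with velocities $\pm1$. They cross every vertical strip, so one could expect a finite critical time, as for parabolic-transport systems \cite{BKL}. The obstruction is of another kind: a solution can never leave a region which it has once occupied.

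To state this, let $\Uc$ be an open subset of $\R^2$ or $\R\times\T$. A \emph{local solution} over $\Uc$ is a function $u\in L^2_{\rm loc}(\Uc,H_0^1(I))$ such that $Pu=0$ in the sense of distributions on $\Uc\times I$. We denote by $S(u)\subset\Uc$ its support as an $H_0^1(I)$-valued function of $(t,x)$.

\begin{theorem}\label{th-support}
Assume {\rm(M)}. Let $u$ be a local solution over $\Uc$, $(t_0,x_0)\in S(u)$ and $v\in b(\bar I)$. If the segment $\{(t_0+t,x_0+vt)\,:\,0\leq t\leq\theta\}$ is contained in $\Uc$, then it is contained in $S(u)$.
\end{theorem}

For non-negative solutions this is a form of the strong maximum principle \cite{Bony}. Here $u$ is complex-valued, and no condition is imposed over $\partial\Uc$. The theorem contains unique continuation across time-like curves of the $(t,x)$-plane, and also, from one side, across the lines of extreme velocity. From the other side it fails across these lines, by finite speed of propagation.

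\subsection*{Outline of the paper}
In Section \ref{sec-strategy} we reduce Theorem \ref{th-main} to a local observability estimate, a construction of wave packets, and Theorem \ref{th-support}. Section \ref{sec-spectral} contains the estimates on the underlying non-selfadjoint Schr\"odinger operators and the construction of the wave packets. The local estimate is proved in Section \ref{sec-local}. Theorem \ref{th-support} is proved in Section \ref{sec-support}, which can be read independently.

\section{Strategy of the proof}\label{sec-strategy}

Theorems \ref{th-classical} and \ref{th-quadratic} are the case $c=0$ of Theorem \ref{th-main}. We prove the latter in this section, from statements whose proofs come later. The letter $C$ denotes positive constants which may change from line to line, and norms without a subscript are $L^2$ norms.

\subsection{Fourier decomposition and finite speed of propagation}

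For $g\in L^2(\Omega)$ we write $g=\sum_ng_n(y)e^{inx}$. The operator $K_n=-\partial_{yy}+inb(y)$, with domain $H^2(I)\cap H^1_0(I)$, is a bounded skew-adjoint perturbation of the Dirichlet Laplacian. Hence $e^{-tK_n}$ is an analytic semigroup of contractions. The solution of \eqref{eq-K} with $u(0)=g$ is
\[
e^{-tK}g=\sum_{n\in\Z}e^{inx}e^{-tK_n}g_n .
\]
The adjoint semigroup $e^{-tK^*}$ is obtained by changing $b$ into $-b$. We write $\supp_x(g)=\pi(\supp(g))$.

\begin{lemma}\label{lem-speed}
For $g\in L^2(\Omega)$ and $t\geq0$ we have $\supp_x(e^{-tK}g)\subset\supp_x(g)+t\,b(\bar I)$. The same holds for $K^*$ and $-b$.
\end{lemma}

\begin{proof}
By the Trotter formula for each $K_n$ and dominated convergence, $e^{-tK}$ is the strong limit of $\big(e^{\frac tN\partial_{yy}}e^{-\frac tNb\partial_x}\big)^N$. The first factor does not enlarge $\supp_x$. The second maps $g$ to $g(x-tb(y)/N,y)$. It remains to note that $b(\bar I)$ is a compact interval.
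\end{proof}

In case (Q) we set
\[
\nu=\frac{q'(0)}{\sqrt2},
\]
and we use the following decay estimate. It is stated in \cite{DR} for $c=0$, and $c$ only contributes a factor $e^{-inct}$.

\begin{proposition}[{\cite[Proposition 2.3]{DR}}]\label{prop-decay}
Assume {\rm(Q)}, and let $\gamma<\nu$ and $T>0$. There is $C>0$ such that $\nr{e^{-tK_n}}\leq Ce^{-\gamma t\sqrt{\abs n}}$ for all $n\in\Z$ and $t\in[0,T]$.
\end{proposition}

This leads to the norms
\[
\nr g_a^2=2\pi\sum_{n\in\Z}e^{2a\sqrt{\abs n}}\nr{g_n}^2,\qquad a\in\R.
\]
They are non-quasianalytic, which will allow us to localize in $x$. We call \emph{Gevrey function} a real smooth function $\chi$, defined on $\T$ or compactly supported in $\R$, such that $\sup|\chi^{(k)}|\leq C^{k+1}(k!)^{5/4}$ for all $k\in\N$. These functions form an algebra which contains cut-off functions and partitions of unity \cite[\S\S1.3--1.4]{Hor}. Choosing $k=\lfloor(R/e)^{4/5}\rfloor$, we see that
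\begin{equation}\label{eq-inf}
\inf_{k\in\N}\ (k!)^{5/4}R^{-k}\leq Ce^{-R^{4/5}/C},\qquad R>0.
\end{equation}
In particular a Gevrey function satisfies $\abs{\hat\chi(n)}\leq Ce^{-\abs n^{4/5}/C}$. Since $\big|\sqrt{\abs n}-\sqrt{\abs m}\big|\leq\sqrt{\abs{n-m}}$, Young's inequality gives, for each $a\in\R$,
\begin{equation}\label{eq-mult}
\nr{\chi g}_a\leq C\nr g_a .
\end{equation}

\subsection{Positive result: observability for $T>\Tg(\Oc)$}

The main step is the following estimate. It is local in $x$, it holds in arbitrarily small time, and it has no remainder term.

\begin{proposition}\label{prop-local}
Let $t_1\in]0,T[$, $a\geq0$, and let $\chi$ be a Gevrey function on $\T$. Assume that for each $x\in\supp(\chi)$ there is $y$ such that $(x,y)\in\Oc$ and, in case {\rm(Q)}, $\nu D(y)<a$. Then there is $C>0$ such that every regular solution satisfies
\[
\nr{\chi u(t_1)}_{-a}\leq C\,\Obs_T(u).
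\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th-main}.{\rm(i)}, assuming Proposition \ref{prop-local}]
\stepp We call \emph{admissible} a Lipschitz curve $X:[0,T]\to\T$ such that $X'\in b(\bar I)$ almost everywhere. We claim that the graph of such a curve meets the open set
\[
A=\big\{(t,x)\in]0,T[\times\T\,:\,\exists y,\ (x,y)\in\Oc\text{ and }t+D(y)<T\big\}.
\]
Indeed, there are $t_0\geq0$ and $y$ with $(X(0)+ct_0,y)\in\Oc$ and $t_0+D(y)<T$. The curve passes through $X(0)+ct_0$ at some time $t\in[0,t_0]$. This is clear if $c=0$, and otherwise $X'$ has the sign of $c$ and $\abs{X'}\geq\abs c$. The horizontal sections of $\Oc$ are open, so after increasing $t$ slightly we have $(t,X(t))\in A$.

The admissible curves form a compact set for the uniform distance. Hence there is $\eta>0$ such that each graph contains a point at distance at least $2\eta$ from the complement of $A$ in $\R\times\T$. Let $A_\eta$ be the compact set of points at distance at least $\eta$ from this complement. We fix $N$ large, and set $h=T/N$ and $t_k=kh$. Then for each admissible curve there is $k\in\{1,\dots,N-1\}$ such that $(t_k,X(t_k))\in A_\eta$. Let $\chi_k$ be a Gevrey function supported in $\{x:(t_k,x)\in A\}$ and equal to $1$ near $\{x:(t_k,x)\in A_\eta\}$.

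\stepp We set $B_{N-1}=e^{-hK}$ and $B_{k-1}=B_k(1-\chi_k)e^{-hK}$. By descending induction,
\[
u(T)=\sum_{k=1}^{N-1}B_k\chi_ku(t_k)+B_0u(0).
\]
By Lemma \ref{lem-speed}, a point of $\supp_x(B_0u(0))$ is the endpoint of a piecewise affine admissible curve such that $X(t_k)\in\supp(1-\chi_k)$ for all $k\in\{1,\dots,N-1\}$. There is no such curve, so $B_0u(0)=0$.

\stepp In case (M) we set $\gamma=0$. In case (Q), by compactness of the supports, we can choose $\gamma\in]0,\nu[$ such that for all $k$ and $x\in\supp(\chi_k)$ there is $y$ with $(x,y)\in\Oc$ and $\nu D(y)<\gamma(T-t_k)$. In both cases $\nr{e^{-hK}g}_{a+\gamma h}\leq C\nr g_a$ for all $a$, by Proposition \ref{prop-decay} in case (Q). The operator $B_k$ contains $N-k$ factors $e^{-hK}$. With \eqref{eq-mult} and Proposition \ref{prop-local} we obtain
\[
\nr{u(T)}\leq C\sum_{k=1}^{N-1}\nr{\chi_ku(t_k)}_{-\gamma(T-t_k)}\leq C\,\Obs_T(u).\qedhere
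\]
\end{proof}

\subsection{Negative result: lack of observability for $T<\Tg(\bar\Oc)$}

In case (Q) we follow the idea of \cite{Koe} and superpose ground states of the operators $K_n$.

\begin{proposition}\label{prop-packet}
Assume {\rm(Q)}, and let $x_0\in\T$, $\e\in]0,1[$ and $r>0$. There is $C>0$ such that for each large $n\in\N$ some regular solution $u$ satisfies, for $t\geq0$ and $(x,y)\in\bar\Omega$,
\begin{align}
\nr{u(t)}&\geq\exp\big(-(1+\e)\nu\sqrt n\,t\big),\label{eq-p1}\\
\abs u+\abs{\partial_yu}&\leq Cn^2\exp\big(-(1-\e)^2\nu\sqrt n\,(t+D(y))\big),\label{eq-p2}\\
\abs u+\abs{\partial_yu}&\leq C\exp\big(-n^{4/5}/C\big)\qquad\text{if }\dist(x,x_0+ct)\geq r.\label{eq-p3}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th-main}.{\rm(ii)}, assuming Proposition \ref{prop-packet} and Theorem \ref{th-support}]
Since $T<\Tg(\bar\Oc)$, there are $x_0\in\T$ and $T'>T$ such that
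\begin{equation}\label{eq-miss}
t\geq0\ \text{ and }\ (x_0+ct,y)\in\bar\Oc\quad\Longrightarrow\quad t+D(y)>T'.
\end{equation}

\stepp Assume (Q). On the compact set $\{(t,x,y)\in[0,T]\times\bar\Oc:t+D(y)\leq T'\}$ we have $\dist(x,x_0+ct)\geq r$ for some $r>0$. The solutions of Proposition \ref{prop-packet} therefore satisfy
\[
\Obs_T(u)\leq Cn^2e^{-(1-\e)^2\nu T'\sqrt n}+Ce^{-n^{4/5}/C}.
\]
We choose $\e$ such that $(1-\e)^2T'>(1+\e)T$. By \eqref{eq-p1}, the inequality \eqref{eq-obs} fails as $n\to+\infty$.

\stepp Assume (M), and suppose that \eqref{eq-obs} holds. By \eqref{eq-miss}, the compact set $\pi(\bar\Oc)$ has an open neighborhood $J$ whose closure does not meet $\{x_0+ct:0\leq t\leq T'\}$. Let $\eta>0$ be small, with $T_1=T+\eta<T'$, and let $\varrho\in C_0^\infty(]0,\eta[^2)$ be non-negative with integral $1$. If $u$ is a regular solution, then so is
\[
\tilde u(t,x,y)=\iint\varrho(t',x')\,u(t+t',x+x',y)\,dt'dx'.
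\]
In the identity $\partial_{yy}\tilde u=(\partial_t+b\partial_x)\tilde u$, the derivatives on the right can be put on $\varrho$. Hence $\nr{\tilde u(t,x)}_{H^2(I)}\leq C\nr u_{L^2(]0,T_1[\times J\times I)}$ for $t\in[0,T]$ and $x\in\pi(\Oc)$, and $\Obs_T(\tilde u)$ has the same bound.

Let $g=g(y)$ be the first eigenfunction of $K_0$. Then $\innp{\tilde u(T)}g$ is a fixed positive multiple of $\innp{u(T_1)}g$. Applying \eqref{eq-obs} to $\tilde u$, we get
\[
\abs{\innp{u(T_1)}g}\leq C\nr u_{L^2(]0,T_1[\times J\times I)}.
\]
By the Riesz theorem there is $f\in L^2(]0,T_1[\times J\times I)$, extended by $0$, such that $\innp{u(T_1)}g=\int_0^{T_1}\innp{u(t)}{f(t)}dt$ for all regular solutions. This means that
\[
w(t)=e^{-(T_1-t)K^*}g-\int_t^{T_1}e^{-(t'-t)K^*}f(t')\,dt'
\]
vanishes at $t=0$. We have $w\in C^0([0,T_1],L^2(\Omega))$, and the energy estimate for each Fourier mode gives $w\in L^2(]0,T_1[\times\T,H_0^1(I))$.

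We set $\check w(t,x,y)=w(T_1-t,-x,y)$ for $t\in[0,T_1]$, and $\check w=0$ for $t>T_1$. This is a local solution over $\Uc=\{(t,x):t>0,\ -x\notin\bar J\}$. Since $\check w(t)\to g$ as $t\to0$, the set $S(\check w)$ contains points $(t_1,x_1)$ arbitrarily close to $(0,-x_0-cT')$. For such a point, the segment $\{(t,x_1+c(t-t_1)):t_1\leq t\leq T'\}$ lies in $\Uc$. By Theorem \ref{th-support} it lies in $S(\check w)$. This is impossible, since $\check w=0$ for $t>T_1$.
\end{proof}

\begin{remark}
The end of this proof applies to any initial state. If the monotone profile $b$ vanishes somewhere, a state can be steered to zero by a control supported in $\omega$ only if it already vanishes over the complement of $\pi(\bar\omega)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th-main}.{\rm(iii)}]
Assume $c\neq0$, so that $\Tg(\bar\Oc)\leq\Tg(\Oc)<+\infty$. Let $x\in\T$ and $\e>0$. There are $t\geq0$ and $y$ with $(x+c\e+ct,y)\in\bar\Oc$ and $t+D(y)\leq\Tg(\bar\Oc)+\e$. A sufficiently close point of $\Oc$ has the form $(x+ct',y')$ with $0\leq t'\leq t+2\e$ and $D(y')\leq D(y)+\e$. Hence $\Tg(\Oc)\leq\Tg(\bar\Oc)+4\e$.
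\end{proof}

\section{Spectral estimates for the Fourier modes}\label{sec-spectral}

In this section we prepare the proof of Proposition \ref{prop-local}, and we prove Proposition \ref{prop-packet}. For $(\tau,n)\in\R\times\Z$ we set
\[
\sigma=\tau+cn,\qquad R=\abs\sigma+\abs n,\qquad V=\tau+nb=\sigma+n(b-c),\qquad L=-\partial_{yy}-iV.
\]
Thus $L$ is the operator $P^*=-\partial_t-b\partial_x-\partial_{yy}$ after a Fourier transform in $(t,x)$. On $H^2(I)\cap H^1_0(I)$ it coincides with $K_n^*-i\tau$.

\subsection{Resolvent and Agmon estimates}

The first lemma is an enhanced dissipation estimate of a familiar type. We use a multiplier argument as in \cite{Wei}.

\begin{lemma}\label{lem-res}
Let $\delta>0$. There is $C>0$ such that
\[
\nr v\leq CR^{-2/3}\nr{Lv},\qquad v\in H^2(I)\cap H_0^1(I),
\]
provided that $R\geq C$ and, in case {\rm(Q)}, $\abs\sigma\geq\delta\abs n$.
\end{lemma}

\begin{proof}
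We first check that $Z=\{\abs V\leq R^{2/3}\}$ has measure at most $CR^{-1/3}$. If $Z\neq\emptyset$ then $\abs\sigma\leq C\abs n+R^{2/3}$, so $\abs n\geq R/C$ for $R$ large. In case (M), $Z$ is an interval on which $\abs{V'}\geq R/C$. In case (Q), $Z$ consists of at most two intervals. On them $\abs nq^2\geq\abs\sigma-R^{2/3}\geq\delta\abs n/2$, so again $\abs{V'}\geq R/C$. This proves the claim. Since $\sup\abs v^2\leq2\nr v\nr{v'}$, we get
\[
\int_Z\abs v^2\leq CR^{-1/3}\nr v\nr{v'}.
\]
Let $m=\max(-1,\min(1,R^{-2/3}V))$, so that $\abs{m'}\leq CR^{1/3}$. The imaginary part of $\innp{Lv}{mv}$ gives
\[
R^{2/3}\int_{I\setminus Z}\abs v^2\leq\int_ImV\abs v^2\leq\nr{Lv}\nr v+CR^{1/3}\nr v\nr{v'}.
\]
Finally $\nr{v'}^2=\Re\innp{Lv}v\leq\nr{Lv}\nr v$. The three inequalities imply $\nr v^2\leq CR^{-2/3}\nr{Lv}\nr v+\frac12\nr v^2$.
\end{proof}

In the remaining region we use a variant of the Agmon estimate of \cite[Proposition 3.10]{DR}. We need a gain of a full power of $\abs n$ on the source term.

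\begin{lemma}\label{lem-Agmon}
Assume {\rm(Q)}. Let $\theta\in]0,1[$, $\delta>0$, $n\neq0$ and $\abs\sigma\leq\delta\abs n$. We set $\Phi=\theta\nu\sqrt{\abs n}\,D$ and $I_\delta=\{y\in I:(1-\theta^2)q(y)^2\leq2\delta\}$. Then for $v\in H^2(I)\cap H_0^1(I)$,
\[
\nr{e^\Phi v}\leq\frac2{\delta\abs n}\nr{e^\Phi Lv}+2\nr{e^\Phi v}_{L^2(I_\delta)}.
\]
\end{lemma}

\begin{proof}
By complex conjugation we can assume $n>0$. With $h=e^\Phi v$ we have
\[
\innp{e^\Phi Lv}h=\nr{h'}^2-\nr{\Phi'h}^2+2i\,\Im\int_I\Phi'h'\bar h-i\int_IV\abs h^2 .
\]
The real part minus the imaginary part is at least $\int_I(V-2\Phi'^2)\abs h^2$. The function $V-2\Phi'^2=\sigma+(1-\theta^2)nq^2$ is at least $\delta n$ outside $I_\delta$, and at least $-\delta n$ on $I_\delta$. Therefore
\[
\delta n\nr h^2\leq2\nr{e^\Phi Lv}\nr h+2\delta n\nr h_{L^2(I_\delta)}\nr h.\qedhere
\]
\end{proof}

\subsection{Solutions localized in time}

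\begin{proposition}\label{prop-source}
Let $\rho$ be a Gevrey function supported in $]-\infty,t_1[$, and let $M,\e>0$. There is $C>0$ such that for $(\tau,n)\in\R\times\Z$ and $g\in L^2(I)$ the function
\[
F=\int_\R e^{-i\tau t}\rho(t)\,e^{-(t_1-t)K_n^*}g\,dt
\]
satisfies
\begin{align*}
\nr F&\leq Ce^{-M\sqrt R}\nr g&&\text{in case {\rm(M)},}\\
\big\|e^{\nu\sqrt{\abs n}D}F\big\|&\leq Ce^{\e\sqrt{\abs n}-M\sqrt{\abs\sigma}}\nr g&&\text{in case {\rm(Q)}.}
\end{align*}
\end{proposition}

\begin{proof}
We can assume that $\nr g=1$ and that $R$ is large. Let $F_k$ be defined as $F$, with $\rho^{(k)}$ in place of $\rho$. Then $F_k\in H^2(I)\cap H^1_0(I)$, and an integration by parts gives
\begin{equation}\label{eq-Fk}
LF_k=-F_{k+1},\qquad\nr{F_k}\leq C^{k+1}(k!)^{5/4}.
\end{equation}
In case (Q) we fix $\theta\in]0,1[$ with $(1-\theta)\nu\max D\leq\e/3$. Then we fix $\delta>0$ so small that $M\sqrt\delta\leq\e/3$ and $\nu D\leq\e/3$ on $I_\delta$.

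\stepp When Lemma \ref{lem-res} applies, we have $\nr F\leq(CR^{-2/3})^k\nr{F_k}$ for all $k$. By \eqref{eq-Fk} and \eqref{eq-inf},
\[
\nr F\leq C\exp\big(-R^{8/15}/C\big).
\]
Since $\frac8{15}>\frac12$, this proves the proposition in case (M), and in case (Q) when $\abs\sigma\geq\delta\abs n$.

\stepp Assume (Q) and $\abs\sigma\leq\delta\abs n$. We apply Lemma \ref{lem-Agmon} to $F_0,\dots,F_{k-1}$ and obtain
\[
\nr{e^\Phi F}\leq\Big(\frac2{\delta\abs n}\Big)^k\nr{e^\Phi F_k}+2e^{\frac\e3\sqrt{\abs n}}\sum_{j=0}^{k-1}\Big(\frac2{\delta\abs n}\Big)^j\nr{F_j}.
\]
We take $k=\lfloor\abs n^{4/5}/C_1\rfloor$, with $C_1$ so large that $(2/(\delta\abs n))^j\nr{F_j}\leq C2^{-j}$ for all $j\leq k$. The first term is then at most $C2^{-k}e^{C\sqrt{\abs n}}$, which is bounded. Hence $\nr{e^\Phi F}\leq Ce^{\frac\e3\sqrt{\abs n}}$. The conclusion follows from the choices of $\theta$ and $\delta$.
\end{proof}

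\subsection{Wave packets}

In this paragraph we assume (Q). For $\xi\in\C$ we set $K_\xi^0=-\partial_{yy}+i\xi q^2$, with domain $H^2(I)\cap H_0^1(I)$. The complex harmonic oscillator $H=-\partial_{yy}+iq'(0)^2y^2$ on $L^2(\R)$ has a compact inverse, and $(1+i)\nu$ is an algebraically simple eigenvalue of $H$. Let $E_n:L^2(I)\to L^2(\R)$ be the isometry which maps $v$, extended by $0$, to $n^{-1/8}v(n^{-1/4}\,\cdot)$. We use two results of Dard\'e and Royer.

\begin{proposition}[{\cite[Propositions 3.6.(ii) and 3.13]{DR}}]\label{prop-DR}\
\begin{enumerate}[\rm(i)]
\item As $n\to+\infty$, $\sqrt n\,E_n(K_n^0)^{-1}E_n^*$ converges to $H^{-1}$ in operator norm.
\item Let $M>0$ and $\e\in]0,1[$. There is $C>0$ such that, if $n\in\N$ and $K_n^0\psi=\lambda\psi$ with $\abs\lambda\leq M\sqrt n$, then
\[
\abs{\psi'(y)}\leq C\sqrt n\,e^{-(1-\e)\nu\sqrt nD(y)}\nr\psi,\qquad y\in\bar I.
\]
\end{enumerate}
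\end{proposition}

The function $D$ increases towards both ends of $I$. Integrating from the boundary, we see that $\abs{\psi(y)}$ satisfies the same bound as $\abs{\psi'(y)}$.

\begin{lemma}\label{lem-branch}
Let $\e\in]0,1[$. There is $\delta\in]0,\e]$ such that for $n$ large there are holomorphic functions $\xi\mapsto\lambda(\xi)\in\C$ and $\xi\mapsto\psi_\xi\in H^2(I)\cap H_0^1(I)$ on the disc $\abs{\xi-n}<\delta n$, with
\[
K^0_\xi\psi_\xi=\lambda(\xi)\psi_\xi,\qquad\tfrac12\leq\nr{\psi_\xi}\leq2,\qquad\abs{\lambda(\xi)-(1+i)\nu\sqrt n}\leq\e\nu\sqrt n.
\]
\end{lemma}

\begin{proof}
For $\abs{\xi-n}\leq n/2$, the sum of the real and imaginary parts of $\langle K^0_\xi v,v\rangle$ is at least $\nr{v'}^2+\frac n4\nr{qv}^2$. Since $\nr v^2\leq2\nr{yv}\nr{v'}$ and $\abs y\leq C\abs{q(y)}$, this is at least $\sqrt n\nr v^2/C$. Thus $K^0_\xi$, which has compact resolvent, is invertible, and
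\[
G_n(z)=\sqrt n\,E_n(K^0_{nz})^{-1}E_n^*
\]
is holomorphic for $\abs{z-1}<\frac12$, with a bound independent of $n$. By the Cauchy estimates and Proposition \ref{prop-DR}.(i), we have $\nr{G_n(z)-H^{-1}}\leq C\delta+o(1)$ for $\abs{z-1}<\delta\leq\frac14$.

We fix a small circle around $((1+i)\nu)^{-1}$. For $\delta$ small and $n$ large, the Riesz projection of $G_n(z)$ for this circle is holomorphic in $z$, and at distance at most $\frac12$ from that of $H^{-1}$. In particular it has rank one. We apply it to the normalized ground state of $H$. We get an eigenvector of $G_n(z)$ with norm in $[\frac12,2]$. Its eigenvalue is holomorphic in $z$ and lies inside the circle. This eigenvalue is not $0$, so the eigenvector has the form $E_n\psi_{nz}$, and we write the eigenvalue as $\sqrt n/\lambda(nz)$. The eigenvalue equation gives the holomorphy in $H^2(I)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-packet}]
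Let $\rho$ be a Gevrey function supported in $]-\frac12,\frac12[$ with $\rho(0)=1$. We set
\[
u(t,x,y)=\sum_{m\in\Z}e^{im(x-x_0-ct)}A(m,t,y),\qquad A(\xi,t,y)=\rho\Big(\frac{\xi-n}{\delta n}\Big)e^{-\lambda(\xi)t}\psi_\xi(y).
\]
This is a regular solution, and the mode $m=n$ gives \eqref{eq-p1}. There are $O(n)$ non-zero terms. For each of them $\sqrt m\geq(1-\e)\sqrt n$ and $\Re\lambda(m)\geq(1-\e)\nu\sqrt n$. Thus \eqref{eq-p2} follows from Proposition \ref{prop-DR}.(ii).

On the disc of Lemma \ref{lem-branch} we have $\Re\lambda(\xi)\geq0$ and $\nr{\psi_\xi}_{C^1}\leq C\nr{\psi_\xi}_{H^2}\leq Cn$. The Cauchy estimates and the Leibniz formula give, for real $\xi$ and $j\in\{0,1\}$,
\[
\big|\partial_\xi^k\partial_y^jA\big|\leq Cn\,(C/n)^k(k!)^{5/4}.
\]
By \eqref{eq-inf}, the Fourier transform of $\partial_y^jA$ with respect to $\xi$, at a point $X\in\R$, is bounded by $Cn^2\exp(-\abs{nX}^{4/5}/C)$. The Poisson summation formula then gives \eqref{eq-p3}.
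\end{proof}

\section{The local observability estimate in small time}\label{sec-local}

In this section we prove Proposition \ref{prop-local}. We regard $P^*W=f$ as an evolution equation in $y$. It can be solved for Gevrey data, and it does not enlarge supports in $(t,x)$. For the one-dimensional heat equation, this way of constructing controls goes back to Jones and Littman \cite{Jon,Lit}, and it underlies the flatness approach \cite{MRR}. In case (Q) we are exactly at the limiting Gevrey order $2$, so we need the sharp growth rate in $y$.

\subsection{The Cauchy problem in $y$}

\begin{lemma}\label{lem-Cauchy}
Let $F\in L^2(I)$, and let $W$ solve $LW=F$ with $W=W'=0$ at one end of $I$. Then for $y\in\bar I$,
\[
\abs{W(y)}+\abs{W'(y)}\leq Ce^{C\sqrt R}\nr F.
\]
In case {\rm(Q)}, for each $\e>0$ we also have
\[
\abs{W(y)}+\abs{W'(y)}\leq C_\e\exp\Big(\abs I\sqrt{\abs\sigma}+(\nu D(y)+\e)\sqrt{\abs n}\Big)\big\|e^{\nu\sqrt{\abs n}D}F\big\|.
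\]
The constants do not depend on $(\tau,n)$.
\end{lemma}

\begin{proof}
Let $\e_1=\e/\abs I$ and $p=\big(1+\abs\sigma+\abs n(\abs{b-c}+\e_1^2)\big)^{1/2}$. Then $\abs V\leq p^2$ and $\abs{p'}\leq C_\e p$. For $E=(\abs{W'}^2+p^2\abs W^2)^{1/2}$ we have
\[
(E^2)'=2\Re\big((p^2-iV)W\overline{W'}\big)+2pp'\abs W^2-2\Re\big(F\overline{W'}\big).
\]
Since $\abs{p^2-iV}\leq\sqrt2p^2$ and $2p\abs W\abs{W'}\leq E^2$, we get $\abs{E'}\leq\big(\frac p{\sqrt2}+C_\e\big)E+\abs F$. By the Gronwall lemma,
\[
E(y)\leq C_\e\int_I\exp\Big(\frac1{\sqrt2}\Big|\int_{y'}^yp\,\Big|\Big)\abs{F(y')}\,dy'.
\]
This gives the first estimate. In case (Q) we have $p\leq1+\sqrt{\abs\sigma}+\sqrt{\abs n}(\abs q+\e_1)$ and $\frac1{\sqrt2}\big|\int_{y'}^y\abs q\big|\leq\nu(D(y)+D(y'))$, which gives the second.
\end{proof}

\subsection{Moving a source term to the observation set}

\begin{proof}[Proof of Proposition \ref{prop-local}]
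\stepp By a Gevrey partition of unity, we can assume that $\chi$ is supported in an open arc $J$ for which there is a set $Y$ of one of the following two kinds. Either $Y$ is a compact interval with non-empty interior and $J\times Y\subset\omega$, or $Y$ consists of one end of $I$ and $J\times Y\subset\Gamma$. In case (Q) we can also assume that $\nu D\leq a-3\e$ on $Y$ for some $\e>0$. In case (M) we set $\e=1$.

Let $g$ satisfy $\nr g_a=1$. By duality it is enough to bound $\innp{\chi u(t_1)}g$ by $C\,\Obs_T(u)$, with $C$ independent of $g$. Let $\rho$ be a Gevrey function with integral $1$, supported in $]t_0,t_1[$ for some $t_0\in]0,t_1[$, and let
\[
f(t)=\rho(t)\,e^{-(t_1-t)K^*}(\chi g).
\]
Then
\begin{equation}\label{eq-dual}
\innp{\chi u(t_1)}g=\int_0^T\innp{u(t)}{f(t)}\,dt.
\end{equation}
We choose $t_0$ close to $t_1$. By Lemma \ref{lem-speed}, $f$ is then supported in $Z\times\bar I$, where $Z$ is a compact subset of $]0,T[\times J$ which does not depend on $g$.

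Let $f^\eta$ be the convolution of $f$ in $(t,x)$ with $\eta^{-2}\rho_0(t/\eta)\rho_0(x/\eta)$, where $\rho_0\geq0$ is a Gevrey function with integral $1$. For small $\eta$ it is supported in $Z'\times\bar I$, with $Z'$ compact in $]0,T[\times J$. Its Fourier transform in $(t,x)$ is that of $f$ multiplied by a scalar factor. This factor is bounded by $1$, and also by $C_\eta e^{-R^{4/5}/C_\eta}$.

\stepp We solve $P^*W_\pm=f^\eta$ with $W_\pm=\partial_yW_\pm=0$ at $y=\pm\ell_\pm$. We set $W_\pm=\sum_{j\geq0}W_{\pm,j}$, where
\begin{align*}
W_{\pm,0}(y)&=-\int_{\pm\ell_\pm}^y(y-y')f^\eta(y')\,dy',\\
W_{\pm,j+1}(y)&=-\int_{\pm\ell_\pm}^y(y-y')\big(\partial_t+b(y')\partial_x\big)W_{\pm,j}(y')\,dy'.
\end{align*}
By induction $|\widehat W_{\pm,j}(\tau,n,y)|\leq C\frac{(CR)^j}{(2j)!}\|\widehat{f^\eta}(\tau,n)\|$, and the sum of these bounds is at most $Ce^{C\sqrt R}\|\widehat{f^\eta}(\tau,n)\|$. Hence the series converges uniformly, with all its derivatives in $(t,x)$. Its sum solves the Cauchy problem, and it is smooth in $(t,x)$ with values in $H^2(I)$. Each term is supported in $Z'\times\bar I$, and therefore so is $W_\pm$.

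\stepp We have $L\widehat W_\pm=\widehat{f^\eta}$, and $\nr{(\chi g)_n}\leq Ce^{-a\sqrt{\abs n}}$ by \eqref{eq-mult}. We combine Lemma \ref{lem-Cauchy} with Proposition \ref{prop-source}, for $M$ large enough. In both cases (M) and (Q) we obtain
\[
|\widehat W_\pm(\tau,n,y)|+|\partial_y\widehat W_\pm(\tau,n,y)|\leq Ce^{-\sqrt{\abs\sigma}-\e\sqrt{\abs n}},\qquad y\in Y.
\]
The right-hand side is integrable on $\R\times\Z$. Thus $W=W_--W_+$ satisfies
\begin{equation}\label{eq-W}
\abs W+\abs{\partial_yW}\leq C\quad\text{on }\R\times\T\times Y,
\end{equation}
with $C$ independent of $g$ and $\eta$.

\stepp Since $Pu=0$ and $P^*W_\pm=f^\eta$, an integration by parts in $(t,x)$ gives
\[
\frac d{dy}\iint\big(\partial_yu\,\overline{W_\pm}-u\,\partial_y\overline{W_\pm}\big)\,dt\,dx=\iint u\,\overline{f^\eta}\,dt\,dx.
\]
We integrate the identity for $W_-$ over $]-\ell_-,y[$, and the one for $W_+$ over $]y,\ell_+[$. For every $y\in\bar I$ we get
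\begin{equation}\label{eq-Green}
\int_0^T\innp{u(t)}{f^\eta(t)}\,dt=\iint_{Z'}\big(\partial_yu\,\overline W-u\,\partial_y\overline W\big)(t,x,y)\,dt\,dx.
\end{equation}
If $Y$ is an end of $I$, then $u=0$ there, and by \eqref{eq-W} the right-hand side is bounded by $C\,\Obs_T(u)$. Otherwise we average \eqref{eq-Green} against a real function $\vartheta\in C_0^\infty(\mathring Y)$ with integral $1$. After an integration by parts in $y$, the right-hand side becomes
\[
-\iiint_{Z'\times Y}u\,\big(\vartheta'\,\overline W+2\vartheta\,\partial_y\overline W\big)\,dt\,dx\,dy,
\]
and it is again bounded by $C\,\Obs_T(u)$. We let $\eta\to0$ and conclude with \eqref{eq-dual}.
\end{proof}

\section{Propagation of the support}\label{sec-support}

In this section we prove Theorem \ref{th-support}. To allow linear changes of the variables $(t,x)$, we consider the operator
\[
\tilde P=a(y)\partial_t+\beta(y)\partial_x-\partial_{yy},
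\]
where $a,\beta\in C^1(\bar I,\R)$ and $a>0$ on $\bar I$. We assume that for some $y_0\in[-\ell_-,\ell_+[$,
\begin{equation}\label{eq-sign}
\beta<0\ \text{ on }[-\ell_-,y_0[\qquad\text{and}\qquad\beta>0\ \text{ on }]y_0,\ell_+].
\end{equation}
The first interval may be empty. The main step is the following result.

\begin{proposition}\label{prop-UC}
Let $\Uc$ be a neighborhood of $0$ in $\R^2$, and let $u\in L^2_{\rm loc}(\Uc,H^1_0(I))$ satisfy $\tilde Pu=0$. If $S(u)\subset\{x\leq At^2\}$ for some $A>0$, then $0\notin S(u)$.
\end{proposition}

After a Laplace transform in $x$, the components of $u$ along the eigenfunctions in $y$ define a holomorphic function on a complex curve $\Sigma$. The assumption on the support makes this function exponentially small where the eigenvalue has a large real part. To treat the small eigenvalues we apply the maximum principle on $\Sigma$. The barrier is a large power of the ratio between the two boundary derivatives of the eigenfunction. In this way we need no information on the branch points of $\Sigma$.

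\subsection{Eigenfunctions for complex parameters}

For $(\mu,k)\in\C^2$, let $\phi=\phi_{\mu,k}$ be the solution of
\[
-\phi''=(\mu a+k^2\beta)\phi,\qquad\phi(-\ell_-)=0,\quad\phi'(-\ell_-)=1.
\]
It is an entire function of $(\mu,k)$. We set
\[
\Sigma=\{(\mu,k)\in\C^2:\phi_{\mu,k}(\ell_+)=0\},\qquad\alpha_-=\int_{-\ell_-}^{y_0}\sqrt{\abs\beta},\qquad\alpha_+=\int_{y_0}^{\ell_+}\sqrt\beta>0,
\]
and
\[
\Psi(\mu,k)=e^{-\alpha_-k}\,\phi_{\mu,k}'(\ell_+).
\]
For $\delta\in]0,1]$ and a large parameter $\lambda$, we work in the bidisc
\[
\Delta=\big\{(\mu,k)\,:\,\abs\mu\leq\delta\lambda^2,\ \abs{k-\lambda}\leq\lambda/4\big\}.
\]
On $\Delta$ we have $\lambda^2/2\leq\Re(k^2)\leq2\lambda^2$. By the equation, the function $E=\log(\abs{\phi'}+\lambda\abs\phi)$ is $C\lambda$-Lipschitz on $\bar I$. In particular $\nr\phi\leq Ce^{C\lambda}$.

\begin{lemma}\label{lem-WKB}
Let $\eta>0$. If $\delta$ is small enough and $\lambda$ is large enough, then
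\[
\big|\log\abs{\Psi(\mu,k)}+\alpha_+\abs{\Im k}\big|\leq\eta\lambda\qquad\text{on }\Sigma\cap\Delta.
\]
\end{lemma}

\begin{proof}
On $\Sigma$ we have $E(-\ell_-)=0$ and $E(\ell_+)=\log\abs{\phi'(\ell_+)}$. It is enough to show that
\[
E(y_0)-E(-\ell_-)=\alpha_-\Re k\qquad\text{and}\qquad E(y_0)-E(\ell_+)=\alpha_+\abs{\Im k},
\]
up to errors of size $\eta\lambda/2$. The first claim is trivial if $y_0=-\ell_-$. Otherwise the two claims have the same form when we take as variable the distance to the corresponding end of $I$. On an interval $[0,\ell]$ we have
\[
\phi''=(z^2p^2-\mu a)\phi,\qquad\phi(0)=0,
\]
where $p=\sqrt{\abs\beta}$ is positive and $C^1$ on $[0,\ell[$. On the left $z=k$. On the right $z=\pm ik$, with the sign for which $\Re z=\abs{\Im k}$. We have to compare $E(\ell)-E(0)$ with $\int_0^\ell g$, where $g=p\,\Re z\geq0$.

We fix a small $r>0$ and work on $[0,\ell-r]$. We set $\phi_\pm=\phi'\pm zp\phi$ and $m=\abs{\phi_+}^2+\abs{\phi_-}^2$. Then $\abs{E-\frac12\log m}\leq C_r$, and
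\[
\abs{\phi_\pm'\mp zp\,\phi_\pm}=\abs{(-\mu a\pm zp')\phi}\leq\epsilon\big(\abs{\phi_+}+\abs{\phi_-}\big),\qquad\epsilon=C_r(\delta\lambda+1).
\]
It follows that
\[
\abs{m'}\leq(2g+4\epsilon)m\qquad\text{and}\qquad\big(\abs{\phi_+}^2-\abs{\phi_-}^2\big)'\geq(2g-4\epsilon)m.
\]
We claim that
\begin{equation}\label{eq-WKB}
\Big|E(\ell-r)-E(0)-\int_0^{\ell-r}g\,\Big|\leq C_r(\delta\lambda+1).
\end{equation}
The estimate on $m'$ gives the upper bound for $E(\ell-r)-E(0)$. If $g\leq2\epsilon$ at some point, then $g\leq C_r\epsilon$ on all of $[0,\ell-r]$, and the same estimate gives the lower bound. If $g>2\epsilon$ everywhere, then $\abs{\phi_+}^2-\abs{\phi_-}^2$ is non-decreasing. It vanishes at $0$, so $\abs{\phi_-}\leq\abs{\phi_+}$. Hence $\abs{\phi_+}'\geq(g-2\epsilon)\abs{\phi_+}$, and the lower bound follows again. This proves \eqref{eq-WKB}.

The interval $[\ell-r,\ell]$ adds an error of at most $Cr\lambda$, with $C$ independent of $r$ and $\delta$. We choose $r$ small, then $\delta$ small, and then $\lambda$ large.
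\end{proof}

\subsection{Unique continuation across a parabola}

\begin{proof}[Proof of Proposition \ref{prop-UC}]
\stepp We choose $r,t_0>0$ with $[-2t_0,2t_0]\times[-2r,2r]\subset\Uc$ and $At_0^2<r$. Let $\chi\in C_0^\infty(]-2r,2r[)$ be equal to $1$ on $[-r,r]$, and let $w=\chi(x)u$. Then $\tilde Pw=\beta\chi'u$ is square integrable. We mollify $w$ in $(t,x)$, and apply the energy inequality $\frac d{dt}\|\sqrt a\,v\|^2\leq2\|\tilde Pv\|\nr v$ to differences of mollifications. This shows that $w\in C^0([-t_0,t_0],L^2(\R\times I))$. For $\abs t\leq t_0$ and $s\in\C$ we set
\[
U(t,s)=\int_\R e^{sx}w(t,x,\cdot)\,dx,\qquad G(t,s)=\int_\R e^{sx}\beta\chi'(x)u(t,x,\cdot)\,dx.
\]
The function $U(t,s)\in L^2(I)$ is entire in $s$. For fixed $s$ it belongs to $L^2(]-t_0,t_0[,H_0^1(I))$, and
\begin{equation}\label{eq-U}
a\,\partial_tU-\partial_{yy}U-s\beta U=G.
\end{equation}
For $\abs t\leq t_0$, the function $w(t)$ is supported in $\{x\leq At^2\}$ and $\chi'u$ is supported in $\{x\leq-r\}$. Hence, for $\Re s\geq0$,
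\begin{equation}\label{eq-UG}
\nr{U(t,s)}\leq Ce^{At^2\Re s},\qquad\int_{-t_0}^{t_0}\nr{G(t,s)}\,dt\leq Ce^{-r\Re s}.
\end{equation}
We set $\eta=\alpha_+/64$ and $\kappa=1/(16A)$. We fix $\delta$ so small that Lemma \ref{lem-WKB} applies, that $\delta^2\leq Ar$, and that $t_1=\delta/(4A)$ is at most $t_0$. From now on the constants may depend on $u$ and $\delta$, but not on $\lambda$.

\stepp We set
\[
M(t,\mu,k)=\int_Ia\,U(t,k^2)\,\phi_{\mu,k}\,dy,\qquad M_0(\mu,k)=M(0,\mu,k).
\]
The function $M_0$ is entire. On $\Sigma$, \eqref{eq-U} gives $\partial_tM+\mu M=\int_IG\phi\,dy$. By \eqref{eq-UG}, for $(\mu,k)\in\Sigma\cap\Delta$ and $\abs t\leq t_1$,
\[
\abs{M_0}\leq Ce^{C\lambda}\Big(e^{t\Re\mu+2At^2\lambda^2}+e^{(\delta t_1-r/2)\lambda^2}\Big).
\]
We choose $t=-\Re\mu/(4A\lambda^2)$. The first exponent is then $-2\kappa(\Re\mu)^2/\lambda^2$. Since $\delta^2\leq Ar$, the second is at most $-2\kappa\delta^2\lambda^2$. Thus
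\begin{equation}\label{eq-M0}
\log\abs{M_0}\leq-\frac{2\kappa(\Re\mu)^2}{\lambda^2}+O(\lambda)\qquad\text{on }\Sigma\cap\Delta.
\end{equation}

\stepp This bound gives nothing near $\mu=0$. To improve it, we set $N=\lfloor16\kappa\delta^2\lambda/\alpha_+\rfloor$ and consider the entire function
\[
F(\mu,k)=M_0(\mu,k)\,\Psi(\mu,k)^N\exp\Big(\frac{\kappa\mu^2}{\lambda^2}-\frac{\alpha_+N}\lambda(k-\lambda)^2\Big).
\]
We have $-2(\Re\mu)^2+\Re(\mu^2)=-\abs\mu^2$. On $\Delta$ we also have $2(\Im k)^2\leq\lambda\abs{\Im k}$, and hence
\[
-\lambda\abs{\Im k}-\Re\big((k-\lambda)^2\big)\leq-\abs{k-\lambda}^2.
\]
Finally $N\eta\lambda\leq\frac14\kappa\delta^2\lambda^2$. With \eqref{eq-M0} and Lemma \ref{lem-WKB}, this gives on $\Sigma\cap\Delta$
\[
\log\abs F\leq-\frac{\kappa\abs\mu^2}{\lambda^2}-\frac{\alpha_+N}\lambda\abs{k-\lambda}^2+\frac14\kappa\delta^2\lambda^2+O(\lambda).
\]
On $\partial\Delta$, either $\abs\mu=\delta\lambda^2$ or $\abs{k-\lambda}=\lambda/4$. So one of the first two terms is $-\kappa\delta^2\lambda^2+O(\lambda)$, and
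\begin{equation}\label{eq-F}
\log\abs F\leq-\frac34\kappa\delta^2\lambda^2+O(\lambda)
\end{equation}
on $\Sigma\cap\partial\Delta$.

The set $\Sigma$ is the zero set of a non-zero entire function on $\C^2$, so it is an analytic set of pure dimension one. By the maximum principle on such sets (see \cite{Chi}), the maximum of $\abs F$ on $\Sigma\cap\Delta$ is attained on $\Sigma\cap\partial\Delta$. Thus \eqref{eq-F} holds on all of $\Sigma\cap\Delta$. If $k=\lambda$ and $\mu$ is real, Lemma \ref{lem-WKB} gives $\log\abs F\geq\log\abs{M_0}-\frac14\kappa\delta^2\lambda^2$. Therefore
\begin{equation}\label{eq-gain}
\log\abs{M_0(\mu,\lambda)}\leq-\frac12\kappa\delta^2\lambda^2+O(\lambda)\qquad\text{if }(\mu,\lambda)\in\Sigma\text{ and }\mu\in[-\delta\lambda^2,\delta\lambda^2].
\end{equation}

\stepp We now take $s=\lambda^2$ and write $U(t)=U(t,\lambda^2)$. The Dirichlet operator $\mathcal L=a^{-1}(-\partial_{yy}-\lambda^2\beta)$ is selfadjoint on $L^2(I,a\,dy)$, and \eqref{eq-U} reads $\partial_tU+\mathcal LU=G/a$. The eigenvalues of $\mathcal L$ are the numbers $\mu$ such that $(\mu,\lambda)\in\Sigma$. They are simple, with eigenfunctions $\phi_{\mu,\lambda}$. Let $\Pi_-$, $\Pi_0$ and $\Pi_+$ be the spectral projections on $]-\infty,-\delta\lambda^2[$, $[-\delta\lambda^2,\delta\lambda^2]$ and $]\delta\lambda^2,+\infty[$.

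By the min-max principle, $\Pi_0$ has rank $O(\lambda)$. The corresponding eigenfunctions satisfy $1=\abs{\phi'(-\ell_-)}\leq C\nr\phi_{H^2}\leq C\lambda^2\nr\phi$. Thus \eqref{eq-gain} gives $\nr{\Pi_0U(0)}\leq\exp(-\frac12\kappa\delta^2\lambda^2+O(\lambda))$. By the Duhamel formula and \eqref{eq-UG},
\[
\nr{\Pi_0U(t)}\leq Ce^{\delta\lambda^2\abs t}\Big(e^{-\frac12\kappa\delta^2\lambda^2+O(\lambda)}+e^{-r\lambda^2}\Big).
\]
For $\Pi_+U$ we use the Duhamel formula forward from $-t_1$, and for $\Pi_-U$ we use it backward from $t_1$. For $\abs t\leq t_1/2$ we obtain
\[
\nr{\Pi_\pm U(t)}\leq Ce^{(At_1^2-\delta t_1/2)\lambda^2}+Ce^{-r\lambda^2}=Ce^{-\delta t_1\lambda^2/4}+Ce^{-r\lambda^2}.
\]
Hence there are $t_2,\e>0$ such that $\nr{U(t,s)}\leq Ce^{-\e s}$ for all $\abs t\leq t_2$ and all large real $s$.

\stepp Let $\abs t\leq t_2$ and $g\in L^2(I)$. The function $s\mapsto e^{\e s}\innp{U(t,s)}g$ is entire of exponential type, and it is bounded on $i\R$ and on $\R_+$. By the Phragm\'en--Lindel\"of principle in two quadrants, it is bounded for $\Re s\geq0$. By the Paley--Wiener theorem, $x\mapsto\innp{w(t,x)}g$ vanishes for $x>-\e$. Thus $u=0$ over a neighborhood of the origin.
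\end{proof}

\subsection{From unique continuation to propagation}

We conclude with a sweeping argument of the kind used in \cite{Bony}.

\begin{proof}[Proof of Theorem \ref{th-support}]
After lifting, we can assume that $\Uc\subset\R^2$. The set $S=S(u)$ is closed in $\Uc$, so it is enough to treat $v\in]\min b,\max b[$. After a translation and the change of variable $x\mapsto x-vt$, which replaces $b$ by $b-v$, we can assume that $(t_0,x_0)=0$, that $v=0$ and that $b$ vanishes at some point of $I$.

Suppose that $(t_1,0)\notin S$ for some $t_1\in]0,\theta]$. We choose $r>0$ such that the rectangle $Q=[-r,t_1]\times[-r,r]$ is contained in $\Uc$ and its side $\{t=t_1\}$ does not meet $S$. Let $B>t_1/r^2$ and $\varphi(t,x)=t-Bx^2$. The function $\varphi$ is negative on the three other sides of $Q$, and it vanishes at $0\in S$. So its maximum on $S\cap Q$ is attained at an interior point $(t_*,x_*)$ of $Q$.

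We set $m=-2Bx_*$, and we choose $m'\neq m$ with $\abs{m'}\max\abs b<1$. In the coordinates
\[
t'=(t-t_*)+m'(x-x_*),\qquad x'=(t-t_*)+m(x-x_*),
\]
we have $P=a\partial_{t'}+\beta\partial_{x'}-\partial_{yy}$, with $a=1+m'b>0$ and $\beta=1+mb$. The function $\beta$ is constant or strictly monotone, and it takes the value $1$ where $b$ vanishes. Hence \eqref{eq-sign} holds, possibly after changing $y$ into $-y$.

On $S\cap Q$ we have $x'-B(x-x_*)^2=\varphi(t,x)-\varphi(t_*,x_*)\leq0$, so $x'\leq C(t'^2+x'^2)$. Near $(t_*,x_*)$ this implies $x'\leq2Ct'^2$. Proposition \ref{prop-UC} then gives $(t_*,x_*)\notin S$, which is a contradiction.
\end{proof}

\end{document}
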